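\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[centering, margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SV}{\mathrm{SV}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bs}{\backslash}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Mass equidistribution without amplification]{Mass equidistribution on a hyperbolic $4$-manifold without amplification}
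\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
De Faveri and Shem-Tov proved quantum unique ergodicity for the Pitale lifts on $\SV_2(\Z)\bs\HH^4$, using a computer-assisted amplifier to exclude scarring on totally geodesic hypersurfaces.

We give a short proof with no amplifier. It starts from the same two earlier theorems, on homogeneity of quantum limits and non-escape of mass. It then uses one Hecke operator at each odd prime, a count of isotropic lines modulo $p$, and the divergence of $\sum 1/p$. No special property of the lifts is needed, so the conclusion holds for all Hecke--Maass cusp forms on this quotient.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak \cite{RS94} predicts that on a negatively curved manifold, the $L^2$-mass of a Laplace eigenfunction becomes uniformly distributed as the eigenvalue grows. For Hecke--Maass forms on congruence surfaces this is a theorem of Lindenstrauss \cite{Lin06}, completed in the non-compact case by Soundararajan \cite{Sou10}. Shem-Tov and Silberman \cite{SS22} treated dimension $3$.

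In dimension $4$, Shem-Tov and Silberman \cite{SS24} showed that a limit measure is built from the volume of the whole space and the volumes of totally geodesic hypersurfaces. De Faveri and Shem-Tov \cite{dFS24} showed that no mass is lost in the cusp. Neither paper excludes the hypersurfaces. Their stabilizers are locally isomorphic to $\SO(1,3)$, which is too large in $\SO(1,4)$ for the general amplifier of Marshall \cite{Mar14}.

De Faveri and Shem-Tov \cite{dFS26} then excluded the hypersurfaces for the lifts of Pitale \cite{Pit05}. Their amplifier exploits the unusually large Hecke eigenvalues of these forms, and its analysis rests on identities in the Hecke algebra of $\mathrm{PGSp}_4$ obtained by computer. It is combined with an induction over subvarieties and a classification of their stabilizers. They also announce a project with Marshall aimed at general Hecke--Maass forms, of which we know no written account.

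\subsection{Non-concentration without an amplifier}

We exclude the hypersurfaces by a direct argument. Each of them has a discriminant, which is a positive integer. We show that mass in discriminant $D$ forces a certain amount of mass in discriminant $Dp^2$ or $Dp^4$, for each prime $p\nmid 2D$, and that these amounts have infinite sum.

Two things make this shorter than the proof in \cite{dFS26}. First, we use the Hecke relation at the \emph{translates} of a hypersurface, and solve it for the single term that returns to the original one. This replaces the amplifier, and it needs neither products of Hecke operators nor formulas for eigenvalues. Second, we use the conclusion of \cite{SS24} that the limit is uniform along each hypersurface. Intersections of hypersurfaces are then null sets, so the induction and the classification are not needed.

\subsection{Statement of results}

Let $V^3=\R+\R\bi+\R\bj$ inside the Hamilton quaternions, and let
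\[
\HH^4=\{z=(x,y)\mid x\in V^3,\ y>0\},\qquad ds^2=y^{-2}(|dx|^2+dy^2).
\]
The lattice $\Gamma=\SV_2(\Z)$ is recalled in Section \ref{sec:group}. We write $X=\Gamma\bs\HH^4$, and $dz$ for the hyperbolic volume scaled to give $X$ mass $1$. A \emph{Hecke--Maass cusp form} on $X$ is a cuspidal joint eigenfunction of the Laplacian and of the Hecke operators at all odd primes. Weak-$*$ limits are taken against $C_c(X)$.

\begin{theorem}[QUE]\label{thm:main}
Let $\phi_n$ be Hecke--Maass cusp forms on $X$ with $\norm{\phi_n}_2=1$ and Laplace eigenvalues tending to infinity. Then $|\phi_n|^2\,dz\to dz$ in the weak-$*$ topology.
\end{theorem}

Take a basis of Hecke eigenforms for the Kohnen plus space of Maass cusp forms of weight $1/2$ on $\Gamma_0(4)$, ordered by their Laplace eigenvalues $\frac14+\frac14r_n^2\to\infty$. Pitale \cite[Theorems 3.3, 4.6, 5.9 and 5.12]{Pit05} lifts the $n$-th of them to a non-zero Hecke--Maass cusp form on $X$ with eigenvalue $\frac94+r_n^2$. Let $\psi_n$ be this lift, scaled to have norm $1$. The main theorem of \cite{dFS26} is the following special case of Theorem \ref{thm:main}.

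\begin{corollary}[QUE for Pitale lifts]\label{cor:lifts}
We have $|\psi_n|^2\,dz\to dz$ in the weak-$*$ topology.
\end{corollary}

A \emph{hyperplane} is a totally geodesic copy $Y$ of $\HH^3$ in $\HH^4$. Let $\Gamma_Y$ be its stabilizer in $\Gamma$. We call $Y$ \emph{periodic} if $\Gamma_Y\bs Y$ has finite volume, and then write $\vol_Y$ for the image in $X$ of the Riemannian probability measure on $\Gamma_Y\bs Y$. The limits left open by \cite{SS24, dFS24} are the countable combinations
\begin{equation}\label{eq:shape}
\mu=w_0\,dz+\sum_{i\ge1}w_i\vol_{Y_i},\qquad w_i\ge0,\qquad \sum_{i\ge0}w_i=1,
\end{equation}
with each $Y_i$ periodic. The new part of the proof is the next result. In it $T_p$ is the Hecke operator attached to $\diag(1,p)$, which is called $T_1(p)$ in \cite{dFS26}.

\begin{theorem}[Non-concentration]\label{thm:nonconc}
Let $\phi_n\in L^2(X)$ be unit vectors, each an eigenfunction of $T_p$ for every odd prime $p$. If $|\phi_n|^2\,dz$ converges weak-$*$ to a measure of the form \eqref{eq:shape}, then $w_i=0$ for all $i\ge1$.
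\end{theorem}

\subsection{Sketch of the proof}

\subsubsection{Three discriminants}

Let $m(d)$ be the total weight in \eqref{eq:shape} of the hyperplanes of discriminant $d$, and let $p\nmid 2D$. Among the $T_p$-translates of a hyperplane of discriminant $Dp^2$, one has discriminant $D$, another $p^2+p$ have discriminant $Dp^2$, and the remaining $p^3$ have discriminant $Dp^4$. We solve the eigenvalue equation for the first translate and take $L^2$-norms. Each hyperplane of discriminant $D$ is reached about $p^3$ times, so
\[
p^3\,m(D)\ll(\lambda+p^2)^2\,m(Dp^2)+p^3\,m(Dp^4),
\]
where $\lambda$ is the size of the eigenvalue. The equation at discriminant $D$ shows that either $\lambda\ll p^2$ or $m(Dp^2)\ge m(D)$. In both cases
\[
m(Dp^2)+m(Dp^4)\gg \frac{m(D)}{p},
\]
and summing over $p$ gives $m(D)=0$.

\subsubsection{Origin of the ingredients}

Hecke translates were first used against scarring by Rudnick and Sarnak \cite{RS94}. Controlling mass by the mass one or two Hecke steps away, for many primes at once, is an idea of Bourgain and Lindenstrauss \cite{BL03}. In \cite{dFS24}, which builds on \cite{Sou10}, one term of a Hecke relation between Fourier coefficients is isolated, and the other terms are sorted by $p$-adic valuation before Cauchy--Schwarz is applied. Our argument is a geometric relative of that step. The description of $T_p$ by isotropic lines is Kneser's neighbor construction \cite{Kne57}, and the pattern $d/p^2,\,d,\,dp^2$ is familiar from the Hecke action on cycles in the Shimura correspondence (cf.\ \cite{KS93}).

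\section{Reduction to non-concentration}\label{sec:reduction}

We quote the homogeneity theorem of Shem-Tov and Silberman \cite{SS24} and the non-escape of mass theorem \cite[Theorem 1]{dFS24}, in the combined form recorded for our lattice in \cite{dFS24}. These two theorems are also the starting point of \cite[Section 2]{dFS26}. No result of \cite{dFS26} is used below.

\begin{proposition}[{\cite[Theorem 2]{dFS24}}]\label{prop:input}
Let $\phi_n$ be as in Theorem \ref{thm:main}, and suppose that $|\phi_n|^2\,dz$ converges weak-$*$ to $\mu$. Then $\mu$ is a countable convex combination of $dz$ and of Riemannian probability measures on totally geodesic hypersurfaces of $X$. That is, $\mu$ has the form \eqref{eq:shape}.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every subsequence of $|\phi_n|^2\,dz$ has a further subsequence that converges weak-$*$. Its limit has the form \eqref{eq:shape} by Proposition \ref{prop:input}, so it equals $dz$ by Theorem \ref{thm:nonconc}.
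\end{proof}

\begin{remark}
We also recover \cite[Theorem 2]{dFS26}, which says that limits of the microlocal lifts of the $\psi_n$ vanish on certain sets $\Gamma yHM\subset\Gamma\bs\SV_2(\R)$. Such a limit projects to $dz$ by Corollary \ref{cor:lifts}, while each of these sets projects to the image of a hyperplane, which is null.
\end{remark}

\section{Preliminaries}

\subsection{The group and the lattice}\label{sec:group}

For a quaternion $\alpha$, let $\bar\alpha$ be its conjugate, and let $\alpha^*$ be obtained by negating its $\bk$-coefficient. We apply both operations to matrices entry by entry. Put
\[
s=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad t_\beta=\begin{pmatrix}1&\beta\\0&1\end{pmatrix}\quad(\beta\in V^3).
\]
The group $G=\SV_2(\R)$ consists of the quaternionic $2\times2$ matrices $g$ with $gs(g^*)^t=s$. It acts on $\HH^4$ by M\"obius transformations, and $G/\{\pm1\}$ is the group of orientation-preserving isometries. It is generated by $s$ and the $t_\beta$, which act by
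\[
s(x,y)=\frac{(-\bar x,y)}{|x|^2+y^2},\qquad t_\beta(x,y)=(x+\beta,y).
\]
The elements of $G$ with entries in $\Z+\Z\bi+\Z\bj+\Z\bk$ form the lattice $\Gamma$. It is generated by $s$ and the $t_\beta$ with $\beta\in V^3(\Z):=\Z+\Z\bi+\Z\bj$. For these facts see \cite[Proposition 3.1]{Pit05} and \cite[Sections 1 and 2]{dFS24}.

\subsection{Hyperplanes and their discriminants}

Let $V=\R\times V^3\times\R$, with the lattice $L=\Z\times V^3(\Z)\times\Z$ and the quadratic form
\[
Q(a,b,c)=|b|^2-ac.
\]
Write $b\cdot x$ for the Euclidean inner product on $V^3$. The hyperplanes of $\HH^4$ are the sets
\[
Y_v=\{(x,y)\mid a(|x|^2+y^2)-2\,b\cdot x+c=0\},\qquad v=(a,b,c),\quad Q(v)>0,
\]
and $Y_v$ determines $v$ up to a scalar. Identify $v$ with the matrix $\left(\begin{smallmatrix}c&b\\ \bar b&a\end{smallmatrix}\right)$, and let $g\in G$ send this matrix to $g\left(\begin{smallmatrix}c&b\\ \bar b&a\end{smallmatrix}\right)\bar g^{\,t}$. On the generators this action reads
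\begin{equation}\label{eq:action}
s(a,b,c)=(c,-\bar b,a),\qquad t_\beta(a,b,c)=(a,\ b+a\beta,\ c+2\,b\cdot\beta+a|\beta|^2).
\end{equation}
These formulas show that $G$ preserves $V$ and $Q$, that $gY_v=Y_{gv}$, and that $\Gamma$ preserves $L$.

Call a hyperplane \emph{rational} if it equals $Y_v$ for some $v\in L$. Taking $v$ primitive, we define its \emph{discriminant} to be the positive integer $\disc Y_v=Q(v)$. The discriminant is $\Gamma$-invariant.

\begin{lemma}[Rationality]\label{lem:rational}
Every periodic hyperplane is rational.
\end{lemma}

\begin{proof}
Let $Y=Y_v$ be periodic. The stabilizer $\Gamma_v$ of the vector $v$ has index at most $2$ in $\Gamma_Y$, so it acts on $v^\perp$ through a lattice in $\SO^+(1,3)$. By the Borel density theorem, a vector fixed by such a lattice is fixed by all of $\SO^+(1,3)$, and is therefore zero. Hence $\R v$ is the full fixed space of $\Gamma_v$ in $V$. Since $\Gamma_v$ preserves $L$, this space is defined by rational linear equations.
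\end{proof}

\subsection{The Hecke operator}\label{sec:hecke}

Let $p$ be an odd prime and $h=\diag(p^{-1/2},p^{1/2})\in G$, so that
\begin{equation}\label{eq:h}
h(a,b,c)=(pa,\,b,\,c/p).
\end{equation}
Fix a set $R$ of representatives for $\Gamma\bs\Gamma h\Gamma$. On $\Gamma$-invariant functions,
\[
T_pf(z)=\sum_{g\in R}f(gz).
\]
The norm of $T_p$ on $L^2(X)$ is at most $|R|$.

We will also let $T_p$ act on functions that live on hyperplanes. Let $\sigma$ be the sum of the $3$-dimensional volume measures of the countably many rational hyperplanes. Two distinct hyperplanes meet in a $\sigma$-null set. Thus $\sigma$ is carried by the set $Z$ of points that lie on exactly one rational hyperplane, and we split
\[
Z=\bigsqcup_{d\ge1}Z(d)
\]
according to the discriminant of that hyperplane. Both $\Gamma$ and $h$ permute the rational hyperplanes, so they preserve $Z$ and $\sigma$. The group $\Gamma/\{\pm1\}$ acts freely outside a $\sigma$-null set, because a non-trivial orientation-preserving isometry has a fixed set of dimension at most $2$. For non-negative $\Gamma$-invariant Borel functions on $Z$ we put
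\[
\langle f_1,f_2\rangle=\int_{\Gamma\bs Z}f_1f_2\,d\sigma,\qquad \norm{f}=\langle f,f\rangle^{1/2}.
\]

\begin{lemma}[Schur test]\label{lem:schur}
Let $A,B\subset Z$ be $\Gamma$-invariant Borel sets with $T_p\one_B\le r$ on $A$. If $f\ge0$ is $\Gamma$-invariant and vanishes outside $B$, then
\[
\norm{\one_A\,T_pf}^2\le r\,\langle f^2,\,T_p\one_A\rangle,
\]
with equality when $r=1$.
\end{lemma}

\begin{proof}
At a point of $A$ the sum $T_pf$ has at most $r$ non-zero terms. Hence $(T_pf)^2\le r\,T_p(f^2)$ on $A$, with equality when $r=1$. It remains to check that $T_p$ is symmetric. Let $\omega=sh$. Then $\omega^2=-1$, so $\omega$ normalizes $\Gamma_0=\Gamma\cap\omega^{-1}\Gamma\omega$. Since $\Gamma h\Gamma=\Gamma\omega\Gamma$, unfolding gives
\[
\langle T_pf_1,f_2\rangle=\int_{\Gamma_0\bs Z}f_1(\omega z)f_2(z)\,d\sigma(z),
\]
and the substitution $z\mapsto\omega z$ exchanges $f_1$ and $f_2$.
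\end{proof}

\section{Counting Hecke translates by discriminant}\label{sec:count}

Fix an odd prime $p$. The form $Q$ is non-degenerate on $L/pL\simeq\F_p^5$. The vector $e=(1,0,0)$ is isotropic, and $(a,b,c)$ is orthogonal to $e$ exactly when $c=0$.

\begin{lemma}[Cosets and isotropic lines]\label{lem:lines}
The group $\Gamma$ is transitive on the isotropic lines of $L/pL$, and $\Gamma h\gamma\mapsto\F_p\,\gamma^{-1}e$ is a bijection from $\Gamma\bs\Gamma h\Gamma$ to the set of these lines.
\end{lemma}

\begin{proof}
Let $(a,b,c)\in L/pL$ be non-zero and isotropic, and use \eqref{eq:action}. If $a=c=0$, a translation makes $c\ne0$. Applying $s$ if necessary, we may therefore assume $a\neq0$. A translation now makes $b=0$, and isotropy forces $c=0$. This proves transitivity.

For the bijection it remains to show that $\Gamma\cap h^{-1}\Gamma h$ is the stabilizer of $\F_pe$. Let $\gamma=\left(\begin{smallmatrix}*&\alpha\\ *&\delta\end{smallmatrix}\right)\in\Gamma$. Then $h\gamma h^{-1}\in\Gamma$ if and only if $p\mid\alpha$, while
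\[
\gamma e=(|\delta|^2,\ \alpha\bar\delta,\ |\alpha|^2).
\]
If $p\mid\alpha$, then $\gamma$ stabilizes $\F_pe$. Conversely, if $\gamma$ stabilizes $\F_pe$, then $p\nmid|\delta|^2$ and $p\mid\alpha\bar\delta$. Multiplying on the right by $\delta$ gives $p\mid\alpha$.
\end{proof}

\begin{proposition}[Discriminants of translates]\label{prop:count}
Let $Y$ be a rational hyperplane of discriminant $d$, where $p\nmid d$ or $p^2\mid d$. Every $gY$ with $g\in R$ has discriminant $d/p^2$, $d$ or $dp^2$, and the number of $g\in R$ of each kind is as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
 & \quad d/p^2\quad & d & \quad dp^2\quad\\ \hline
p\nmid d & 0 & \text{at most }(p+1)^2 & p^3\pm p\\
p^2\mid d & 1 & p^2+p & p^3
\end{array}
\]
\end{proposition}

\begin{proof}
Write $Y=Y_v$ with $v\in L$ primitive. Consider a coset $\Gamma h\gamma$ and its line $\ell=\F_p\gamma^{-1}e$, and put $\gamma v=(a,b,c)$. Then $\ell\perp v$ if and only if $p\mid c$, and $h\gamma v=(pa,b,c/p)$ by \eqref{eq:h}. We rescale this vector to a primitive element of $L$.
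\begin{itemize}
\item If $p\nmid c$, we get $(p^2a,pb,c)$, and the discriminant is $dp^2$.
\item If $p\mid b$ and $p^2\mid c$, then $p\nmid a$. We get $(a,b/p,c/p^2)$, and the discriminant is $d/p^2$. Since $d=|b|^2-ac$, this case occurs exactly when $\ell=\F_pv$ and $p^2\mid d$.
\item Otherwise $(pa,b,c/p)$ is integral and primitive, and the discriminant is $d$.
\end{itemize}
By Lemma \ref{lem:lines} it remains to count the isotropic lines inside and outside $v^\perp$. Recall that over $\F_p$ a smooth conic has $p+1$ points, and a smooth quadric surface has $(p+1)^2$ or $p^2+1$ points.

There are $p^3$ isotropic lines outside $e^\perp$, spanned by the vectors $(|b|^2,b,1)$. Those inside $e^\perp$ are $\F_pe$ and $p(p+1)$ others, spanned by $(a,b,0)$ with $a$ arbitrary and $b$ representing a point of the conic $|b|^2=0$. If $p^2\mid d$, then $\F_pv$ is isotropic, so by transitivity the same counts hold with $v$ in place of $e$. This gives the second row.

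If $p\nmid d$, then $v^\perp$ is non-degenerate of dimension $4$. It therefore contains $(p+1)^2$ or $p^2+1$ of the $p^3+p^2+p+1$ isotropic lines. This gives the first row.
\end{proof}

\section{Proof of Theorem \ref{thm:nonconc}}\label{sec:proof}

Let $\phi_n$ and its limit $\mu$ be as in Theorem \ref{thm:nonconc}. The $Y_i$ are rational by Lemma \ref{lem:rational}, so we may define
\[
m(d)=\sum_{i\ge1:\ \disc Y_i=d}w_i,\qquad\text{and then}\qquad\sum_{d\ge1}m(d)\le1.
\]
Lift $\mu$ to the locally finite $\Gamma$-invariant measure $\nu$ on $\HH^4$ given by
\[
\int_{\HH^4}f\,d\nu=\int_X\sum_{\gamma\in\Gamma/\{\pm1\}}f(\gamma z)\,d\mu(z)=\lim_{n\to\infty}\int_{\HH^4}f\,|\phi_n|^2\,dz\qquad(f\in C_c(\HH^4)).
\]
By unfolding, the lift of $\vol_Y$ is the restriction of $\sigma$ to $\Gamma Y$, divided by the volume of $\Gamma_Y\bs Y$. Hence
\begin{equation}\label{eq:density}
\nu=w_0\,dz+u^2\,d\sigma\qquad\text{and}\qquad\norm{u\,\one_{Z(d)}}^2=m(d),
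\end{equation}
where $u\ge0$ is a $\Gamma$-invariant function on $Z$ that takes a constant value $u(Y)$ along each rational hyperplane $Y$. The function $u$ need not be a Hecke eigenfunction, but it inherits the triangle inequalities that the eigenvalue equation implies.

\begin{lemma}[The Hecke relation in the limit]\label{lem:triangle}
For each odd prime $p$ there is $\lambda\ge0$ with the following property. For every $z\in Z$, each of the $|R|+1$ numbers
\[
\lambda\,u(z),\qquad u(gz)\quad(g\in R)
\]
is at most the sum of the others.
\end{lemma}

\begin{proof}
Write $T_p\phi_n=\lambda_n\phi_n$. Since $|\lambda_n|\le|R|$, we may pass to a subsequence along which $|\lambda_n|$ tends to some $\lambda$. Let $f\in C_c(\HH^4)$ be non-negative. The vectors $-\lambda_n\phi_n$ and $\phi_n\circ g$ ($g\in R$) add up to zero in $L^2(\HH^4,f\,dz)$, so the norm of each is at most the sum of the other norms. As $n\to\infty$ these norms tend to
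\[
\lambda\Big(\int f\,d\nu\Big)^{1/2}\qquad\text{and}\qquad\Big(\int f\circ g^{-1}\,d\nu\Big)^{1/2}.
\]
Let $Y$ be the rational hyperplane through $z$, and let $E\subset Y$ be a closed ball of $Y$ with $\sigma(E)=1$. Now let $f$ decrease to $\one_E$. By \eqref{eq:density}, the displayed quantities tend to $\lambda\,\nu(E)^{1/2}=\lambda\,u(z)$ and $\nu(gE)^{1/2}=u(gY)=u(gz)$. The inequalities are preserved under both limits.
\end{proof}

\begin{proposition}[Comparison of masses]\label{prop:compare}
For every $D\ge1$ and every prime $p\nmid 2D$,
\[
m(D)\ll p\,m(Dp^2)+m(Dp^4),
\]
with an absolute implied constant.
\end{proposition}

\begin{proof}
For $k=0,1,2$, let $\one_k$ be the indicator function of $Z(Dp^{2k})$ and let $u_k=u\one_k$. Thus $\norm{u_k}^2=m(Dp^{2k})$. The values of $T_p\one_k$ on $Z(Dp^{2j})$ are the entries of the table in Proposition \ref{prop:count}, so Lemma \ref{lem:schur} gives
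\begin{equation}\label{eq:upper}
\begin{aligned}
\norm{\one_0T_pu_0}&\le(p+1)^2\norm{u_0}, &\qquad \norm{\one_0T_pu_1}&\le(p^3+p)^{1/2}\norm{u_1},\\
\norm{\one_1T_pu_1}&\le(p^2+p)\norm{u_1}, &\qquad \norm{\one_1T_pu_2}&\le p^{3/2}\norm{u_2}.
\end{aligned}
\end{equation}
Since $T_p\one_0=1$ on $Z(Dp^2)$, the case of equality in Lemma \ref{lem:schur} also gives a lower bound:
\begin{equation}\label{eq:lower}
\norm{\one_1T_pu_0}^2=\langle u_0^2,\,T_p\one_1\rangle\ge(p^3-p)\norm{u_0}^2.
\end{equation}

We apply Lemma \ref{lem:triangle} in two ways. For $z\in Z(D)$ we bound $\lambda u(z)$ by the other terms. For $z\in Z(Dp^2)$ exactly one $g\in R$ has $gz\in Z(D)$, and we bound this $u(gz)$ by the other terms. The resulting pointwise inequalities are
\begin{align*}
\lambda u_0&\le\one_0T_pu_0+\one_0T_pu_1,\\
\one_1T_pu_0&\le\lambda u_1+\one_1T_pu_1+\one_1T_pu_2.
\end{align*}
Taking norms and using \eqref{eq:upper} and \eqref{eq:lower}, we obtain
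\begin{align}
\lambda\norm{u_0}&\le(p+1)^2\norm{u_0}+(p^3+p)^{1/2}\norm{u_1},\label{eq:first}\\
(p^3-p)^{1/2}\norm{u_0}&\le(\lambda+p^2+p)\norm{u_1}+p^{3/2}\norm{u_2}.\label{eq:second}
\end{align}
If $\norm{u_0}\le\norm{u_1}$ there is nothing to prove. Otherwise \eqref{eq:first} gives $\lambda\ll p^2$, and then \eqref{eq:second} gives $\norm{u_0}\ll p^{1/2}\norm{u_1}+\norm{u_2}$. Squaring proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonconc}]
Fix $D\ge1$. Divide the inequality of Proposition \ref{prop:compare} by $p$ and sum over the primes $p\nmid 2D$ up to $P$. The integers $Dp^2$ and $Dp^4$ are all distinct, so
\[
m(D)\sum_{\substack{p\le P\\ p\nmid 2D}}\frac1p\ \ll\ \sum_{p\nmid 2D}\big(m(Dp^2)+m(Dp^4)\big)\ \le\ 1.
\]
The sum on the left is unbounded as $P\to\infty$. Hence $m(D)=0$ for every $D$, and so $w_i=0$ for every $i\ge1$.
\end{proof}

\begin{thebibliography}{99}

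\bibitem{BL03}
J.~Bourgain and E.~Lindenstrauss.
\newblock Entropy of quantum limits.
\newblock \emph{Comm. Math. Phys.}, 233:153--171, 2003.

\bibitem{dFS24}
A.~de Faveri and Z.~Shem-Tov.
\newblock Non-escape of mass for arithmetic quantum limits on hyperbolic $4$-manifolds.
\newblock arXiv:2405.04221, 2024.

\bibitem{dFS26}
A.~de Faveri and Z.~Shem-Tov.
\newblock Mass equidistribution for lifts on hyperbolic $4$-manifolds.
\newblock arXiv:2603.01817, 2026.

\bibitem{KS93}
S.~Katok and P.~Sarnak.
\newblock Heegner points, cycles and Maass forms.
\newblock \emph{Israel J. Math.}, 84:193--227, 1993.

\bibitem{Kne57}
M.~Kneser.
\newblock Klassenzahlen definiter quadratischer Formen.
\newblock \emph{Arch. Math.}, 8:241--250, 1957.

\bibitem{Lin06}
E.~Lindenstrauss.
\newblock Invariant measures and arithmetic quantum unique ergodicity.
\newblock \emph{Ann. of Math. (2)}, 163:165--219, 2006.

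\bibitem{Mar14}
S.~Marshall.
\newblock Upper bounds for Maass forms on semisimple groups.
\newblock Preprint, 2014.

\bibitem{Pit05}
A.~Pitale.
\newblock Lifting from $\widetilde{\SL}(2)$ to $\mathrm{GSpin}(1,4)$.
\newblock \emph{Int. Math. Res. Not.}, (63):3919--3966, 2005.

\bibitem{RS94}
Z.~Rudnick and P.~Sarnak.
\newblock The behaviour of eigenstates of arithmetic hyperbolic manifolds.
\newblock \emph{Comm. Math. Phys.}, 161:195--213, 1994.

\bibitem{SS22}
Z.~Shem-Tov and L.~Silberman.
\newblock Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces.
\newblock Preprint, 2022.

\bibitem{SS24}
Z.~Shem-Tov and L.~Silberman.
\newblock Homogeneity of arithmetic quantum limits for hyperbolic $4$-manifolds.
\newblock arXiv:2402.18218, 2024.

\bibitem{Sou10}
K.~Soundararajan.
\newblock Quantum unique ergodicity for $\SL_2(\Z)\bs\HH$.
\newblock \emph{Ann. of Math. (2)}, 172:1529--1538, 2010.

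\end{thebibliography}

\end{document}
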